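# Boundary measurements and conformal invariance of the dimer model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that conformal invariance of a planar dimer model can be detected on its boundary. Take any sequence of weighted planar bipartite graphs whose boundary monomer correlations are asymptotic to $a(b)a(w)/|z_b-z_w|$, for points $z_b,z_w$ that fill a circle. We prove that the faces can be placed in the disk so that all height correlations converge to those of the Gaussian free field with Dirichlet boundary conditions. No assumption is made on the interior of the graphs. The theorem applies to all plabic graphs with cyclically symmetric critical weights, and to planar Ising models with conformally covariant boundary correlations.

## Introduction

The boundary measurements of a weighted planar bipartite graph form a point of the totally nonnegative Grassmannian [Pos]. Galashin [Gal1] studied the points that come from Kenyon's critical weights [Ken02], and computed them by a formula in which the graph does not appear. He closed by asking about conformal invariance for the underlying graphs [Gal1, §10.7]. This suggests a more basic question. Many graphs, with arbitrary degrees and weights, share the same boundary measurements. If these measurements are critical, must the model be conformally invariant in the bulk? We prove that it must.

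The convergence theorems for dimer heights known to us all use information about the interior of the graph. They concern specific lattices [Ken01, Pet, Hua], isoradial graphs [dT], or Temperleyan graphs on which random walk satisfies an invariance principle and crossing estimates [BLR]. For general graphs there is the theorem of Chelkak–Laslier–Russkikh [CLR2]. It requires perfect t-embeddings that converge to a Lorentz-minimal surface and satisfy a fatness condition. It gives convergence of the gradients of height correlations, without identifying the coupling function or excluding a random additive constant. Our hypothesis is of a different kind, and neither theorem contains the other. Under it, we construct the embedding and identify both the coupling function and the boundary condition.

Total positivity takes the place of regularity theory. It forbids a discrete holomorphic function to have an interior zero unless its boundary values wind. So evaluation at a vertex is a functional that does not vanish on invertible holomorphic functions. By the argument of Gleason and Kahane–Żelazko [Gle, KZ], in the real-linear form of Kowalski–Słodkowski [KS], such a functional is evaluation at a point of the disk. Nonvanishing exponential solutions play a similar part in the Calderón problem [AP]. We also use t-embeddings and origami maps [KLRR, CLR1], their construction from boundary data in the Grassmannian [Gal2], and Kenyon's moment computation [Ken01].

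## 1. Main results

### 1.1. Critical boundary data

Let $G$ be a finite connected plane bipartite graph with positive edge weights and at least one perfect matching. Let $Z(G)$ be its dimer partition function. The *monomer correlation* of a black vertex $b$ and a white vertex $w$ is
$$C(b,w):=Z(G-b-w)/Z(G).$$
Let $M$ be the random perfect matching. The *height fluctuation* $H$ is the function on faces that vanishes on the outer face and increases by $\mathbf 1_{e\in M}-\mathbb P(e\in M)$ when we cross an edge $e$ with its black end on the left.

**Definition 1.1.** A sequence $(G_n)$ is *asymptotically critical* if one can mark distinct vertices $p$ on the outer face of $G_n$, and give them numbers $a(p)>0$ and angles $\theta(p)\in[0,\pi)$ weakly increasing counterclockwise, so that:

1. every subinterval of $[0,\pi)$ contains the angles of marked vertices of both colors for all large $n$;
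2. for each $\delta>0$, uniformly over marked $b,w$ with $|\sin(\theta(b)-\theta(w))|\ge\delta$,
$$C(b,w)=(1+o(1))\,\frac{a(b)\,a(w)}{|\sin(\theta(b)-\theta(w))|}.$$

The numbers $C(b,w)$ are ratios of boundary measurements. The right-hand side is the two-point function of a free fermion at the points $e^{2i\theta}$ of the unit circle; compare [PR].

### 1.2. Conformal invariance

Let $\mathbb D$ be the open unit disk.

**Theorem 1.2.** *Let $(G_n)$ be asymptotically critical. There are maps $z_n$ from the bounded faces of $G_n$ to $\mathbb C$ with the following properties.*

*(i) The image of $z_n$ converges to $\overline{\mathbb D}$ in the Hausdorff metric. Uniformly, faces with a common vertex have images at distance $o(1)$, and a face containing a marked vertex $p$ is sent to $e^{2i\theta(p)}+o(1)$.*

*(ii) If $v_1^n,\dots,v_m^n$ are faces such that $z_n(v^n_j)$ converge to distinct points $z_j\in\overline{\mathbb D}$, then*
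$$\mathbb E\prod_{j=1}^m H(v_j^n)\longrightarrow\sum_{\text{pairings}}\ \prod_{\{j,l\}}\frac1{2\pi^2}\log\left|\frac{1-z_j\bar z_l}{z_j-z_l}\right|. \tag{1.1}$$

The limit is the correlation function of $\pi^{-1/2}$ times the Dirichlet Gaussian free field in $\mathbb D$. The map $z_n$ is built explicitly from the inverse Kasteleyn matrix, whose bulk asymptotics are given in Theorem 6.1.

**Remark 1.3.** We prove convergence of correlation functions at distinct points, and do not claim convergence as random distributions. The hypothesis gives no control of variances: one can attach a large graph inside a face by a single edge without changing $C$.

### 1.3. Plabic graphs

Consider a reduced graph for the top cell of $\mathrm{Gr}_{\ge0}(k,n)$, with the critical weights for the angles $\pi r/n$. Its boundary measurement is the cyclically symmetric point $X_0^{(k,n)}$ [Gal1, §1.7].

**Corollary 1.4.** *Let $G_n$ be any connected planar bipartite graph in a disk with boundary measurement $X_0^{(k,n)}$, where $k=k(n)$. Let $I$ be a $k$-subset of $[n]$ such that the cyclic gaps of $I$ and of its complement are $o(n)$. Then Theorem 1.2 applies to the dimer model on almost perfect matchings with boundary $I$.*

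This answers the conformal invariance question of [Gal1] for the cyclically symmetric weights and every plabic tiling. The set $I$ need not have a limiting density, and $k/n$ may tend to $0$. Some condition on $I$ is needed, since a reduced graph has only one matching whose boundary is a given cyclic interval [MS].

### 1.4. The Ising model

**Corollary 1.5.** *Consider ferromagnetic Ising models with free boundary conditions on arbitrary connected simple planar graphs. Suppose that there are marked outer vertices, with increasing and asymptotically dense angles, such that*
$$\langle\sigma_p\sigma_q\rangle=(1+o(1))\frac{a(p)a(q)}{|\sin(\theta(p)-\theta(q))|}$$
*uniformly as in Definition 1.1. Then there are maps $z_n$ on bounded faces, with images converging to $\overline{\mathbb D}$, for which the nesting field of the double random current satisfies (1.1).*

On the critical square lattice, convergence of the nesting field is a theorem of Duminil-Copin–Lis–Qian [DLQ], who also prove convergence in law.

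## 2. Background and reductions

### 2.1. Kasteleyn matrices

Suppose that $G$ has $2N$ marked vertices $p_0,\dots,p_{2N-1}$, in counterclockwise order, with $p_r$ white exactly when $r$ is even. We identify $p_r$ with the angle $\theta_r:=\pi r/2N$. We write $t$ for white and $s$ for black marked vertices.

Let $K(w,b)$ be a real Kasteleyn matrix. The product of its signs around a bounded face with $2\ell$ sides, counted with multiplicity, is $(-1)^{\ell-1}$. Attach to each marked vertex $p$ a *leg* $p\hat p$ of weight $1$. The legs cut the outer face into $2N$ *boundary faces*.

A *black function* is $F=\sum_t c_tK^{-1}(\cdot,t)$, and the $c_t$ are its *sources*. Setting $F(\hat t):=-c_t$ makes $\sum_bK(w,b)F(b)=0$ at every white vertex of $G$. *White functions* $F^\circ$ are defined symmetrically. The *boundary vector* of $F$ is
$$(\partial F)_{2j}:=(-1)^jNc_{p_{2j}},\qquad(\partial F)_{2j+1}:=(-1)^jF(p_{2j+1}).$$
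A *pair* consists of two vertices of $G$ of the same color on a common face. A black pair has *rank two* if the black functions take all values on it.

**Lemma 2.1.** *The signs of $K$ at the marked vertices can be chosen so that the following hold.*

*(i) Let $B$ be a black pair or empty, and $W$ a white pair or empty. For sets $S,T$ of black and white marked vertices with $|B|+|S|=|W|+|T|$,*
$$\det K^{-1}[B\cup S,W\cup T]=\epsilon(B,W)\,\sigma(S,T)\,\frac{Z(G-B-W-S-T)}{Z(G)}.$$
*Here $\epsilon,\sigma$ are signs, and $\sigma(S,T)$ depends only on the order in which the elements of $S$ and $T$ interleave. (Both sides are zero if a vertex is repeated.) Also, $K^{-1}(s,t)\sin(s-t)\ge0$.*

*(ii) If a real black function $F$ vanishes on a pair of rank two, then $\partial F$ has at most $N-3$ sign changes.*

*Proof.* We use Kasteleyn's theorem with boundary [Spe, Theorem 2], with the face conditions of [AGPR, §4]. Take a connected bipartite graph in a disk with black boundary vertices of degree one. Suppose the above sign condition holds on all faces except the boundary face between the last and first boundary vertices. Then the maximal minors that use all interior columns are, up to a common sign, the partition functions with prescribed boundary. Consequently the boundary values of the kernel, with alternating signs, form a totally nonnegative subspace.

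Apply this to $G$ with its legs, lengthening the legs at black vertices by one edge. The leg signs can be chosen to satisfy the face conditions. After absorbing signs into the marked vertices, the vectors $\partial F$ form a totally nonnegative subspace.

Now attach a pendant vertex to each vertex of $B$ and of $W$, inside the common face. Each pair adds four sides to a face, so the face conditions persist. The new kernel consists of the functions that vanish on $B$ and may have extra sources on $W$. Its boundary vectors again have Plücker coordinates of one sign. For $W=\emptyset$ this gives (ii), because vectors in a totally nonnegative $d$-plane have at most $d-1$ sign changes [GK].

Consider the Plücker coordinate indexed by $S$ together with the white marked vertices outside $T$. It is a fixed multiple of the minor in (i), times a sign $\sigma(S,T)$ from Laplace expansion. Because of the factors $(-1)^j$, this sign is unchanged when an element of $S$ or $T$ moves two steps through unoccupied positions. The absolute value of the minor is given by Jacobi's identity. The case $B=W=\emptyset$, $|S|=1$ gives the sign of $K^{-1}(s,t)$. ∎

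### 2.2. Reduction to nondegenerate graphs

Let $G=G_n$ be asymptotically critical. Multiplying the edge weights at each marked vertex $p$ by $a(p)$ preserves the dimer measure and makes $a\equiv1$. For fixed $N$, keep $2N$ marked vertices of alternating colors whose angles tend to $\theta_0,\dots,\theta_{2N-1}$. If $N=N_n\to\infty$ slowly enough, then
$$|K^{-1}(s,t)\sin(s-t)-1|<N^{-2}\qquad\text{for all }s,t. \tag{2.1}$$
This is the only hypothesis used below. It fixes the signs in Lemma 2.1 and is symmetric under exchanging the colors and replacing $K$ by $-K^{\mathsf T}$. So each statement below also holds with the colors exchanged. We suppress $n$, and all $o(1)$ terms are uniform over vertices and faces.

A *prism* is the product of an even cycle with an edge, and the copies of that edge are its *rungs*. Enlarge $G$ as follows.

- Surround $G$ by a prism with $2N$ rungs, and join the inner end of the $r$-th rung to $p_r$. The outer ends become the marked vertices.
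- Subdivide each edge of $G$, and each of these $2N$ joining edges, into five edges.
- In each bounded face, other than the quadrilaterals of the outer prism, place another prism. Join every corner of the face to two rungs of its own, keeping the graph plane and bipartite.

Give weight $\varepsilon$ to the cycle edges of all prisms and to the edges added at corners. A subdivided edge passes its weight to its first piece, and all other new edges have weight $1$. Call the result $G_\varepsilon$. At $\varepsilon=0$ it has the dimer measure and the marked monomer correlations of $G$. Hence (2.1) persists for small $\varepsilon>0$.

**Lemma 2.2.** *Let $U$ be a nonempty set of vertices of $G_\varepsilon$ of one color that omits at least two vertices of this color. Then $U$ has at least $|U|+2$ neighbors.*

*Proof.* Extend a perfect matching of $G$ by the rungs and by alternate edges of the subdivided paths. Form a digraph whose nodes are the matched edges, with an arrow $e\to e'$ when the black end of $e$ is adjacent to the white end of $e'$.

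The rungs of a prism form a cycle with arrows in both directions. Every other node has arrows to two rungs, and from two rungs, of the prism in each adjacent face. Each subdivided path carries at least two nodes. So the prisms in adjacent faces are linked in each direction by two disjoint paths. The same holds for the outer prism and the union of the other prisms.

Thus the digraph stays strongly connected when any one node is deleted. For white $U$, the nodes meeting $U$ therefore receive arrows from at least two other nodes. The black case is symmetric. ∎

Finally, split vertices until all degrees, legs included, are at most three. A split replaces a vertex by two vertices joined through a new vertex of degree two, using edges of weight $1$. It changes neither the faces nor the dimer measure. Until the last paragraph of Section 7, $G$ denotes the resulting graph.

The dual of $G$ is a triangulated disk $\Sigma$. Its vertices are the faces of $G$, its black and white triangles are the trivalent vertices, and the vertices of degree two correspond to diagonals. A *leg triangle* is a triangle with a side on $\partial\Sigma$. By Lemma 2.2, each leg triangle shares a diagonal with a non-leg triangle of the same color.

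For a white triangle $\Delta$, dual to $w$, let $V^\bullet(\Delta)$ be the formal real span of the neighbors of $w$, modulo $\sum_bK(w,b)b$. Let $V^\circ(\Delta):=\mathbb Rw$. For black triangles, exchange the colors. We extend functions linearly to these spaces.

**Lemma 2.3.** *Let $\Delta$ be a white non-leg triangle, coming from the vertex $w$ of $G_\varepsilon$. For distinct $t,t'\ne w$, the functions $K^{-1}(\cdot,t)$ and $K^{-1}(\cdot,t')$ are independent on $V^\bullet(\Delta)$. Black functions also have rank two on white leg triangles. For each black $b$, we have $K^{-1}(b,t)=0$ for at most two $t$.*

*Proof.* The sides of $\Delta$ divide the edges at $w$ into three nonempty groups. Delete $t,t'$ from $G_\varepsilon$ and replace $w$ by three vertices, one for each group. By Lemma 2.1 we must find a perfect matching of this graph.

We check Hall's condition for a set consisting of $j$ copies of $w$ and a set $U$ of other white vertices. If $U=\emptyset$, the groups supply $j$ neighbors. Otherwise apply Lemma 2.2 to $U$ if $j\le2$, and to $U\cup\{w\}$ if $j=3$.

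In the leg triangle at $t$, the value at $\hat t$ is $-c_t$. The values at the other two sides are proportional when $c_t=0$, and one of these sides belongs to a non-leg triangle. Values at black vertices joined through a vertex of degree two are also proportional. The remaining claims follow. ∎

## 3. Evaluation at a vertex

Let $\mathcal W$ be the algebra of power series $f(z)$ with $\|f\|:=\sum|\text{coefficients}|<\infty$. For $f\in\mathcal W$ put
$$X_f:=\sum_t\frac{ie^{it}f(e^{2it})}{N}K^{-1}(\cdot,t),\qquad Y_f:=-\sum_s\frac{ie^{is}f(e^{2is})}{N}K^{-1}(s,\cdot).$$
Set $\eta_b:=X_1(b)$ and $\eta_w:=Y_1(w)$. For $\deg f<N$ and $z=e^{2i\theta}$, partial fractions give
$$\sum_t\frac{ie^{it}f(e^{2it})}{N\sin(\theta-t)}=\frac{2e^{i\theta}f(z)}{1-z^N}.$$
Together with (2.1), this yields
$$X_f(s)=e^{is}f(e^{2is})+O(\|f\|N^{-2}\log N), \tag{3.1}$$
and likewise for $Y_f(t)$. Reducing $f$ modulo $z^N-1$ changes neither $X_f$ nor the bound $\|f\|$ for the worse. Hence (3.1) holds with error $o(1)$ for every fixed $f\in\mathcal W$.

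**Lemma 3.1.** *For large $n$, the function $\operatorname{Re}X_{g-c}$ does not vanish on any pair of rank two in either of these cases:*

*(a) $g$ is a fixed polynomial and $c$ is at distance at least a fixed $\delta>0$ from $g(\overline{\mathbb D})$;*

*(b) $\deg g<N$, $\|g\|\le1$ and $|c|\ge10$.*

*Proof.* Let $f=g-c$. By (3.1), $(\partial X_f)_r=(1+o(1))\,i^{1-r}e^{i\theta_r}f(e^{2i\theta_r})$. The function $f$ has no zeros in $\overline{\mathbb D}$. So the argument of this coordinate decreases by $\pi/2$ at each step, and by $(N-\frac32)\pi$ in total, in both cases up to an error smaller than $0.3$. The real part therefore has at least $N-2$ sign changes. Apply Lemma 2.1(ii). ∎

Taking $g=0$ shows that $\eta_b,\eta_{b'}$ are independent over $\mathbb R$ for every pair of rank two. By Lemma 2.3, $\eta$ never vanishes. Let $\zeta(b)$ be the point of $\overline{\mathbb D}$ nearest to $X_z(b)/\eta_b$.

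**Proposition 3.2.** *Fix $f\in\mathcal W$. If $\{b,b'\}$ is a pair, then $\zeta(b)-\zeta(b')=o(1)$. For every real combination $\beta$ of $b$ and $b'$,*
$$X_f(\beta)=\eta_\beta\big(f(\zeta(b))+o(1)\big).$$

*Proof.* Every black vertex is proportional, on black functions, to a member of a pair of rank two. So it suffices to treat a sequence of such pairs. Define $\varphi_n(f)\in\mathbb C$ by requiring
$$\operatorname{Re}X_f(\beta)=\operatorname{Re}(\eta_\beta\varphi_n(f))\qquad\text{for }\beta=b,b'.$$
The map $\varphi_n$ is real-linear and fixes the constants. By Lemma 3.1(b), $|\varphi_n(f)|\le10\|f\|$. Pass to a subsequence along which $\varphi_n\to\varphi$ pointwise. By Lemma 3.1(a) and continuity, $\varphi(f)\in f(\overline{\mathbb D})$ for all $f\in\mathcal W$.

Write $\varphi=\varphi^++\varphi^-$, with $\varphi^+$ complex-linear and $\varphi^-$ antilinear. For real $\alpha$ and complex $k$ we have $\varphi(e^{i\alpha}e^{kz})\neq0$. Hence $|\varphi^+(e^{kz})|\ne|\varphi^-(e^{kz})|$, and by continuity from $k=0$ the first is always the larger.

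The function $k\mapsto\varphi^+(e^{kz})$ is entire, has no zeros, is $O(e^{|k|})$, and equals $1$ at $0$. So it is $e^{k\lambda}$ with $|\lambda|\le1$. The function $e^{-k\lambda}\overline{\varphi^-(e^{kz})}$ is entire, bounded, and zero at $k=0$, so it vanishes. Comparing Taylor coefficients gives $\varphi(f)=f(\lambda)$.

Applying this to $f$ and $if$ gives $X_f(\beta)=\eta_\beta(f(\lambda)+o(1))$. The case $f=z$ shows that $\zeta(b),\zeta(b')\to\lambda$. ∎

Thus $\zeta$ is defined, up to $o(1)$, on the vertices and the triangles of $\Sigma$. By (3.1), the two boundary faces at $p_r$ have $\zeta=e^{2i\theta_r}+o(1)$. Let $\zeta^\circ$ be the corresponding position defined from the functions $Y_f$.

## 4. The t-embedding

For a black function $F$ and a white function $F^\circ$, define the *primitive* $\Phi(F,F^\circ)$ on the vertices of $\Sigma$. It increases by $K(w,b)F(b)F^\circ(w)$ when we cross $wb$ with $b$ on the left. Extend it affinely to the triangles.

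A tangent vector $\xi$ to a triangle $\Delta$ is a real combination of its sides. It therefore determines $\beta\in V^\bullet(\Delta)$ and $\gamma\in V^\circ(\Delta)$ such that
$$d\Phi(F,F^\circ)(\xi)=F(\beta)F^\circ(\gamma)\qquad\text{for all }F,F^\circ. \tag{4.1}$$

We will use the following *parity rule*. Suppose that $F,F^\circ$ vanish nowhere on $G$, and consider the increments of $\Phi$ along the dual edges leaving an interior face $v$. Two consecutive increments, across $wb$ and $wb'$, have ratio $-K(w,b')F(b')/(K(w,b)F(b))$. By the Kasteleyn condition, the product of these ratios over the white vertices of $v$ is a negative real number. The same holds for the black vertices of $v$.

Put
$$\tau:=\pi\Phi(X_1,Y_1),\qquad\mathcal O:=\pi\Phi(X_1,\overline{Y_1}).$$
These are the t-embedding and its origami map. By (3.1), the counterclockwise increment of $\Phi(X_f,Y_g)$ across the leg at $p_r$ is
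$$\tfrac iN\,z\,f(z)g(z)+o(1/N),\qquad z=e^{2i\theta_r}. \tag{4.2}$$
For $f=g=1$ the error is $o(N^{-2})$. After a translation, $\tau(\partial\Sigma)$ therefore bounds a strictly convex $2N$-gon $\Omega$ that converges to $\overline{\mathbb D}$.

**Lemma 4.1.** *The map $\tau$ is a homeomorphism from $\Sigma$ onto $\Omega$.*

*Proof.* All triangles have nondegenerate images, by Lemmas 2.3 and 3.1. By the parity rule, at an interior vertex the signed angles of the white triangles sum to $\pi$ modulo $2\pi$. So their unsigned angles sum to at least $\pi$, and the same holds for the black triangles. At a boundary vertex, the unsigned angles sum to at least the angle of $\Omega$. By Euler's formula these lower bounds add up to $\pi$ times the number of triangles. Hence they are all equalities.

It follows that all triangles at a boundary vertex are positively oriented, and that all white triangles at an interior vertex have the same orientation. Every edge of $\Sigma$ that is not a diagonal or a boundary edge borders a white triangle. So positive orientation propagates from the boundary to all white triangles, and likewise to all black ones. Thus $\tau$ is a local homeomorphism that is injective on the boundary, and hence a homeomorphism. ∎

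We identify $\Sigma$ with $\Omega$, and $\Omega$ with $\overline{\mathbb D}$ by a radial map that moves points by $o(1)$.

**Lemma 4.2.** *Uniformly and up to additive constants, $\mathcal O=o(1)$ and, for fixed $f,g\in\mathcal W$,*
$$\pi\Phi(\operatorname{Re}X_f,\operatorname{Re}Y_g)=\tfrac12\operatorname{Re}\int_0^{\tau}fg\,dz+o(1).$$

*Proof.* By (4.1) and Proposition 3.2, on every triangle $|d\mathcal O|=|d\tau|$ and
$$\pi\,d\Phi(X_f,Y_g)=\big(f(\zeta)g(\zeta^\circ)+o(1)\big)d\tau,\qquad\pi\,d\Phi(X_f,\overline{Y_g})=\big(f(\zeta)\overline{g(\zeta^\circ)}+o(1)\big)d\mathcal O.$$
So these primitives are uniformly Lipschitz on $\Omega$.

Let $\psi:=\pi\Phi(X_z,Y_1)-\tau^2/2$. By (4.2), we may normalize it to be $o(1)$ on $\partial\Omega$. We have $\bar\partial\psi=o(1)$ and $\partial\psi=\zeta-\tau+o(1)$. Stokes' formula gives
$$\int_\Omega\big(|\partial\psi|^2-|\bar\partial\psi|^2\big)=\frac1{2i}\oint\bar\psi\,d\psi=o(1).$$
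Hence $\zeta-\tau\to0$ in $L^2$. In the same way, $\zeta^\circ-\tau\to0$ in $L^2$.

Let $\mathcal O_\infty$ be a subsequential uniform limit of $\mathcal O$. Taking $(f,g)=(z,1)$ and $(1,z)$ shows that $z\,d\mathcal O_\infty$ and $\bar z\,d\mathcal O_\infty$ are closed. Thus $\mathcal O_\infty$ is constant. The two forms above therefore converge weakly to $fg\,dz$ and to $0$. It remains to use $\operatorname{Re}X\operatorname{Re}Y=\frac12\operatorname{Re}(XY+X\overline Y)$ and the Lipschitz bound. ∎

## 5. Comparing the two positions

We have shown that $\zeta$ and $\tau$ agree in $L^2$. We need them to agree uniformly.

### 5.1. Bumps

A *bump* is a nonzero smooth function $\chi\ge0$ supported on a short subinterval of $(0,\pi)$. We regard its support as an arc of the circle. Define
$$f_\chi(z):=\int\frac{2ie^{it}\chi(t)\,dt}{z-e^{2it}}\in\mathcal W,\qquad F_\chi:=\operatorname{Re}X_{f_\chi},\qquad F_\chi^\circ:=\operatorname{Re}Y_{f_\chi}.$$
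Expanding $\chi$ in odd Fourier modes shows that $F_\chi$ has sources $\pi\chi(t)/N$. Similarly, $F^\circ_\chi$ has sources $-\pi\chi(s)/N$.

We use the half-plane coordinate $x(z)=i(1+z)/(1-z)$, which equals $-\cot\theta$ at $z=e^{2i\theta}$. Cyclically relabeling the marked vertices, with a sign change for each one that passes $\theta=\pi$, rotates the whole picture. So we may assume that the limit points under discussion differ from $z=1$. In this coordinate,
$$r_\chi(x):=\frac{z-1}{2i}f_\chi(z)=\int\frac{\chi(t)\,dt}{(x+\cot t)\sin t}.$$
As a normalized bump shrinks to a point with coordinate $y$, the function $r_\chi$ tends to $1/(x-y)$.

For $\lambda\in\overline{\mathbb D}\setminus\{1\}$, let
$$Q_\lambda(x):=(x-x(\lambda))(x-\overline{x(\lambda)}),\qquad A_\lambda:=\mathbb R[x]/(Q_\lambda).$$
The algebra $A_\lambda$ is $\mathbb C$ if $|\lambda|<1$, and the dual numbers if $|\lambda|=1$. If $\chi_1,\chi_2$ have disjoint supports that avoid $\lambda$, then $r_{\chi_1},r_{\chi_2}$ form a basis of $A_\lambda$. Indeed, the determinant of $1/(x-y_1)$ and $1/(x-y_2)$ has constant sign for $y_1<y_2$. Similarly, by Lemmas 2.1 and 2.3, $F_{\chi_1},F_{\chi_2}$ are independent on every white non-leg triangle.

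**Lemma 5.1.** *Let $\Delta$ be white non-leg triangles with $\zeta(\Delta)\to\lambda$. Let $\chi_1,\chi_2,\chi_3$ be bumps with disjoint supports avoiding $\lambda$. Then the linear relation among the $F_{\chi_j}$ on $V^\bullet(\Delta)$ converges to the linear relation among the $r_{\chi_j}$ in $A_\lambda$.*

*Proof.* Let $F=\sum\alpha_jF_{\chi_j}$ vanish on $V^\bullet(\Delta)$, where $\alpha$ is a unit vector. Along a subsequence $\alpha$ converges, and we let $r$ be the corresponding combination of the $r_{\chi_j}$. By Proposition 3.2, $r(x(\lambda))=0$. This suffices if $|\lambda|<1$.

Suppose $|\lambda|=1$. Up to a factor independent of $s$, the value $F(s)$ is the determinant of the three functions $F_{\chi_j}$ at $s$ and at two neighbors of $\Delta$. By Lemma 2.1(i), it does not change sign for $s$ near $\lambda$. By (3.1) neither does $r$, so its zero at $x(\lambda)$ is double. ∎

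### 5.2. Saddles

**Proposition 5.2.** *Uniformly on $\Sigma$, we have $\zeta=\tau+o(1)$ and $\zeta^\circ=\tau+o(1)$. In particular, all triangles have diameter $o(1)$.*

*Proof.* The claim holds at boundary vertices. Suppose that interior vertices $v$ satisfy $\zeta(v)\to\lambda$ and $\tau(v)\to\mu\ne\lambda$. Choose a white non-leg triangle $\Delta$ at $v$.

Take narrow bumps $\chi_0,\dots,\chi_3$ at four boundary points different from $\lambda,\mu$, with coordinates $y_0,\dots,y_3$. Let $F$ be the normalized combination of $F_{\chi_1},F_{\chi_2},F_{\chi_3}$ that vanishes on $\Delta$. Let $r$ be its limit from Lemma 5.1, and put $u:=\Phi(F,F^\circ_{\chi_0})$. By Lemma 4.2, $u$ converges uniformly, up to an additive constant, to
$$u_*=\text{const}\cdot\operatorname{Im}\int r\,r_{\chi_0}\,dx.$$
As the bumps shrink, $r$ tends to a nonzero multiple of $Q_\lambda/\prod_{j=1}^3(x-y_j)$. So for narrow bumps, the three coefficients of $r$ are nonzero and $r\ne0$ on the support of $\chi_0$. The boundary values of $u$ are therefore constant on the four *gaps* between the supports. They are monotone along each support, in the same direction as those of $u_*$.

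We claim that
$$u(v)=u_*(\lambda)+o(1). \tag{5.1}$$

*Step 1: finding a saddle.* Call a white triangle *null* if $F$ vanishes on it. If $F$ vanishes at all black vertices of an interior face, then $u$ is constant on the dual edges leaving this face, and all white triangles there are null.

Follow a path of non-diagonal edges from $v$ to $\partial\Sigma$. Stop at the first face $v'$ that is a boundary face or contains a black vertex with $F\ne0$. Then $u(v')=u(v)$, and every face visited lies on a null triangle. By Proposition 3.2, the limit of $F$, viewed as an element of $\mathcal W$, is $o(1)$ at the positions $\zeta$ of these faces. These positions move in steps $o(1)$, and $\lambda$ is an isolated zero. Hence $\zeta(v')\to\lambda$.

If $v'$ is a boundary face, or its null triangle is a leg triangle, then $u(v)$ is the value of $u$ at a boundary vertex near $\lambda$. This proves (5.1) in that case.

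Otherwise, $v'$ contains two black vertices $b,b'$ of a null non-leg triangle, and a third black vertex $b''$ with $F(b'')\ne0$. Perturb the sources of $F$ and $F^\circ_{\chi_0}$ slightly, within their supports. By Lemma 2.3, we can make both functions nowhere zero on $G$ and prescribe the signs of $F(b)$ and $F(b')$.

Choose these signs so that the increments of $u$ around $v'$ change sign at a white vertex on the arc from $b'$ to $b''$, and again on the arc from $b''$ to $b$. By the parity rule there are then at least three sign changes at white vertices, and at least one at a black vertex. So there are four edges at $v'$ along which $u$ alternately increases and decreases. The perturbation can be made so small that $u$ changes by $o(1)$ and its boundary behavior is preserved.

*Step 2: comparing saddle values.* By the parity rule, $u$ has no interior local extremum. The four edges therefore extend to strictly monotone paths ending on $\partial\Sigma$. Increasing and decreasing paths are disjoint away from $v'$, so their endpoints alternate. Each endpoint lies in a boundary arc on which $u-u(v')$ has constant sign, and each such arc contains a gap. Thus:

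$(*)$ two opposite gaps are joined by a path on which $u\ge u(v')$, and the other two by a path on which $u\le u(v')$.

If $|\lambda|<1$, then $\lambda$ is a critical point of the harmonic function $u_*$. The same argument gives $(*)$ for $u_*$, with the value $u_*(\lambda)$ and with the same division of the gaps. The upper path of either function meets the lower path of the other. Hence $u(v')=u_*(\lambda)+o(1)$.

If $|\lambda|=1$, make this comparison with the function $u_*$ attached to a nearby point of $\mathbb D$. That function depends continuously on the point. This proves (5.1).

*Step 3: conclusion.* By (5.1), $u_*(\mu)=u_*(\lambda)$. Shrinking the bumps, we get
$$\operatorname{Im}\int_{x(\lambda)}^{x(\mu)}\frac{Q_\lambda(x)\,dx}{(x-y_1)(x-y_2)(x-y_3)(x-y_0)}=0$$
for all but finitely many real $y_0$. Take the path of integration to be a simple arc with interior in the upper half-plane. As a function of $y_0$, the left side is the Cauchy transform of a nonzero density on this arc and its mirror image. Every component of the complement of these arcs meets the real line, so the transform vanishes identically. This contradicts the jump formula. ∎

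## 6. The coupling function

**Theorem 6.1.** *Fix $\delta>0$. Let $\Delta,\Delta'$ be triangles containing points $z,z'$ with $|z-z'|\ge\delta$. Uniformly over $\beta\in V^\bullet(\Delta)$ and $\gamma\in V^\circ(\Delta')$,*
$$K^{-1}(\beta,\gamma)=\operatorname{Re}\left[\frac{i\,\eta_\beta\eta_\gamma}{z-z'}+\frac{i\,\bar\eta_\beta\eta_\gamma}{1-\bar zz'}\right]+o(|\eta_\beta\eta_\gamma|).$$

The estimate holds up to the boundary in both variables.

*Proof.* We may assume that $z\to\lambda$ and $z'\to\mu\ne\lambda$. Fix bumps $\chi_1,\chi_2$ with disjoint supports away from $\lambda,\mu$. Put $\|\beta\|:=|F_{\chi_1}(\beta)|+|F_{\chi_2}(\beta)|$, and define $\|\gamma\|$ from $F^\circ_{\chi_1},F^\circ_{\chi_2}$ in the same way. By Proposition 3.2, $\|\beta\|=O(|\eta_\beta|)$ and $\|\gamma\|=O(|\eta_\gamma|)$.

On functions with no sources nearby, $\beta$ agrees with an element of $V^\bullet$ of a nearby white non-leg triangle; see the proof of Lemma 2.3. We will express $K^{-1}(\beta,\gamma)$ through such functions. So we may assume that $\Delta$ is white, $\Delta'$ is black, and neither is a leg triangle. There are then unique numbers $m_{jl}$ with
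$$K^{-1}(\beta,\gamma)=\sum_{j,l=1}^2m_{jl}F_{\chi_j}(\beta)F^\circ_{\chi_l}(\gamma).$$
Let $A:=A_\lambda$ and $A':=A_\mu$, with variables $x$ and $y$. In $A\otimes A'$, put
$$\mathsf M:=\sum m_{jl}\,r_{\chi_j}(x)r_{\chi_l}(y),\qquad\kappa:=\frac1{x-y}.$$

It suffices to prove that $\mathsf M\to\kappa$. Indeed, by Proposition 3.2,
$$F_\chi(\beta)=\operatorname{Re}\frac{2i\eta_\beta\, r_\chi(x(\lambda))}{\lambda-1}+o(|\eta_\beta|),$$
and similarly for $F^\circ_\chi(\gamma)$. Applying these two real functionals to $\kappa$ gives the stated formula.

We view elements of $A\otimes A'$ as $2\times2$ matrices. The unit $\kappa$ has rank two, since its inverse $x\otimes1-1\otimes y$ does.

*Step 1: an inequality.* Choose distinct real points $s_1,\dots,s_k,t_1,\dots,t_k$, avoiding $x(\lambda),x(\mu)$ and the supports of $\chi_1,\chi_2$. Place narrow bumps at them. Form the minor of $K^{-1}$ whose rows are a pair at $\Delta$ and the bumps at the $s_j$, and whose columns are a pair at $\Delta'$ and the bumps at the $t_j$.

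By Lemma 2.1(i) and multilinearity, the ratio of this minor to its $k\times k$ bump minor has a weak sign that does not depend on the bumps. Taking the Schur complement, we obtain
$$\epsilon\det(\mathsf M-D)\ge0, \tag{6.1}$$
with $\epsilon=\pm1$ constant along a subsequence. By Lemma 5.1 and (2.1), $D$ converges as $n\to\infty$. As the bumps then shrink, Cauchy's determinant formula shows that the limit tends to
$$\kappa-\kappa\,\frac{\rho(x)}{\rho(y)},\qquad\rho(x):=\prod_j\frac{x-s_j}{x-t_j}.$$

The constants and the functions $(x-s)/(x-t)$ generate the whole unit group of $\mathbb R[x]/(Q_\lambda Q_\mu)=A\times A'$. To see this, note that the functions $1/(x-t)$ span this algebra, so the subgroup they generate is open. Its elements also realize both signs at $x(\lambda)$ and at $x(\mu)$ independently, when these points are real. Hence the elements $\rho(x)/\rho(y)$ are dense in $\{\alpha\otimes\alpha':\alpha\in A,\ \alpha'\in A'\}$.

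*Step 2: one bounded row suffices.* Suppose that for some constant $C$ there is a nonzero $\beta\in V^\bullet(\Delta)$ with
$$|K^{-1}(\beta,\gamma)|\le C\|\beta\|\|\gamma\|\qquad\text{for all }\gamma\in V^\circ(\Delta'). \tag{6.2}$$
We show that $\mathsf M\to\kappa$.

By (6.2), $\det\mathsf M=O(\|\mathsf M\|)$. Suppose that $\|\mathsf M\|\to\infty$ and $\mathsf M/\|\mathsf M\|\to\mathsf M_\infty$ along a subsequence. Divide (6.1) by $\|\mathsf M\|$ and pass to the limit. We find that the polarized determinant $\langle\mathsf M_\infty,(\alpha\otimes\alpha')\kappa\rangle$ is bounded on one side. By scaling $\alpha$, it vanishes. The elements $(\alpha\otimes\alpha')\kappa$ span $A\otimes A'$, so $\mathsf M_\infty=0$, a contradiction.

Thus we may assume $\mathsf M\to\kappa+E$. Then
$$\epsilon\det\big(E+(\alpha\otimes\alpha')\kappa\big)\ge0\qquad\text{for all }\alpha,\alpha'.$$
Fix a unit $\alpha'$ and write $E=(L\otimes\alpha')\kappa$ with $L\in\operatorname{End}_{\mathbb R}(A)$. Then $\det(L+\alpha)$ has constant weak sign for $\alpha\in A$, and large scalars $\alpha$ show that the sign is $+$. This forces $L$ to be multiplication by an element of $A$:

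- If $A=\mathbb C$, write $L(z)=L^+z+L^-\bar z$. Then $\det(L+\alpha)=|L^++\alpha|^2-|L^-|^2$, so $L^-=0$.
- If $A$ is the dual numbers, then in the natural basis $\det(L+\alpha)=(L_{11}+\alpha_0)(L_{22}+\alpha_0)-L_{12}(L_{21}+\alpha_1)$. So $L_{12}=0$ and $L_{11}=L_{22}$.

Hence $(x-y)E\in A\otimes\alpha'$ for every unit $\alpha'\in A'$. Taking two independent units gives $E=0$.

*Step 3: propagation from the boundary.* Choose a bump $\chi$, supported away from $\mu$ and from $\chi_1,\chi_2$, such that the segments from its support to $\lambda$ avoid $\mu$.

For $j=1,2$, consider the determinant of $K^{-1}(s,\cdot)$ and $F^\circ_{\chi_j}$ on $V^\circ(\Delta')$, normalized by that of $F^\circ_{\chi_1}$ and $F^\circ_{\chi_2}$. By Lemma 2.1(i), it has constant sign as $s$ ranges over the support of $\chi$. By Lemma 5.1, its average against $\chi$ is bounded. So Markov's inequality gives an $s$ at which both determinants are bounded. Since $\|s\|\asymp1$, the bound (6.2) holds for $\beta=s$.

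Follow a path from $s$ to $\Delta$ that stays within $o(1)$ of a segment and avoids the vertices of $\Sigma$. List the white non-leg triangles that it crosses. Between two consecutive ones it crosses only black triangles and leg triangles. So their spaces $V^\bullet$ contain nonzero elements that agree on $F_{\chi_1}$, $F_{\chi_2}$ and all $K^{-1}(\cdot,\gamma)$. The first triangle is related to $s$ in the same way.

For each listed triangle, compare its matrix $(m_{jl})$ with the matrix that represents $\kappa$ at its position. The latter is bounded along the path. Suppose the two differ somewhere by more than a fixed $\varepsilon_0>0$, and take the first such triangle. It inherits (6.2) from its predecessor, or from $s$. Passing to a subsequence along which its position converges, we contradict Step 2. ∎

## 7. Proof of Theorem 1.2

Extend $H$ affinely to the triangles of $\Sigma$. It vanishes on $\partial\Sigma$. Given faces $v_j$ with $\tau(v_j)$ converging to distinct points $z_j$, join them to $\partial\Omega$ by parallel segments in a generic direction. These segments stay a positive distance apart, and $H(v_j)$ is the integral of $dH$ along the $j$-th one.

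Let $\xi_j$ be tangent vectors to the segments, and let $\beta_j,\gamma_j$ be as in (4.1). Kenyon's formula for edge probabilities [Ken97] and multilinearity give
$$\mathbb E\prod_jdH(\xi_j)=\det\big[\mathbf 1_{j\ne l}\,K^{-1}(\beta_j,\gamma_l)\big].$$
Substitute Theorem 6.1. Since $\pi|\eta_{\beta_j}\eta_{\gamma_j}|=|d\tau(\xi_j)|$, the error terms integrate to $o(1)$.

In the expansion of the main term, each index $j$ contributes one of $d\tau,d\bar\tau,d\mathcal O,d\bar{\mathcal O}$, divided by $\pi$, with a smooth coefficient. The terms containing $d\mathcal O$ or $d\bar{\mathcal O}$ integrate to $o(1)$, by Lemma 4.2 and integration by parts. Write $z^+=z$ and $z^-=\bar z$. The remaining integrand is
$$(2\pi)^{-m}\sum_{\epsilon\in\{\pm\}^m}\det\big[\mathbf 1_{j\ne l}\,k_{\epsilon_j\epsilon_l}(z_j,z_l)\big]\prod_jdz_j^{\epsilon_j},$$
where
$$k_{++}(z,z')=\frac i{z-z'},\qquad k_{-+}(z,z')=\frac i{1-\bar zz'},\qquad k_{--}=\overline{k_{++}},\qquad k_{+-}=\overline{k_{-+}}.$$

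Put $(\omega_j,h_j)=(z_j,1)$ if $\epsilon_j=+$, and $(\omega_j,h_j)=(1/\bar z_j,1/\bar z_j)$ otherwise. Then $k_{\epsilon_j\epsilon_l}(z_j,z_l)=ih_jh_l/(\omega_j-\omega_l)$. By [Ken01, Lemma 3.1],
$$\det\left[\frac{\mathbf 1_{j\ne l}}{\omega_j-\omega_l}\right]=\sum_{\text{pairings}}\prod_{\{j,l\}}\frac1{(\omega_j-\omega_l)^2}.$$
So the integrand is the sum over pairings of products of its $m=2$ cases. For $m=2$ it equals
$$-\frac1{2\pi^2}\operatorname{Re}\left[\frac{dz\,dz'}{(z-z')^2}+\frac{dz\,d\bar z'}{(1-z\bar z')^2}\right]=d_zd_{z'}\,\frac1{2\pi^2}\log\left|\frac{1-z\bar z'}{z-z'}\right|.$$
The logarithm vanishes when either point is on the circle. Integrating gives (1.1) for the modified graphs.

We now return to the original graph $G_n$. As $\varepsilon\to0$, the inverse Kasteleyn matrix of $G_\varepsilon$ converges. The increments of $\tau$ across the edges of weight $\varepsilon$ tend to zero. So do those across the rungs of the inner prisms, because $\eta$ vanishes there at $\varepsilon=0$. We may thus choose $\varepsilon=\varepsilon_n$ so that $\tau$ oscillates by at most $1/n$ over each face of $G_n$, including each boundary face. We may also arrange that all height correlations of order at most $n$ change by at most $1/n$. Let $z_n(v)$ be the value of $\tau$ at any face of $G_\varepsilon$ inside $v$. Then (ii) follows from the above, and (i) follows from Lemma 4.1 and Propositions 3.2 and 5.2. ∎

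## 8. Applications

*Proof of Corollary 1.4.* Let $b_1,\dots,b_n$ be the black boundary vertices. Delete $b_q$ for $q\notin I$ and mark its white neighbor $w_q$. Mark $b_p$ for $p\in I$. Give the marked vertex with index $r$ the angle $\theta_r=\pi(r-1)/n$, reflecting the disk if necessary. The vertices $w_q$ are distinct, since $k\ge2$ and all Plücker coordinates are positive.

Up to the weight of the edge $b_qw_q$, the correlation $C(b_p,w_q)$ equals $\Delta_{(I\setminus p)\cup q}/\Delta_I$. The Plücker coordinates of $X_0^{(k,n)}$ are $\Delta_J=\prod_{r<r'\in J}\sin(\theta_{r'}-\theta_r)$ [Karp]. Therefore
$$\frac{\Delta_{(I\setminus p)\cup q}}{\Delta_I}=\frac{\prod_{r\in I}|\sin(\theta_q-\theta_r)|}{\prod_{r\in I\setminus p}|\sin(\theta_p-\theta_r)|}\cdot\frac1{|\sin(\theta_p-\theta_q)|}.$$
So the second condition of Definition 1.1 holds exactly. The first is the hypothesis on $I$. ∎

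*Proof of Corollary 1.5.* Consider Dubédat's bipartite graph [Dub]. It has a quadrilateral for each Ising edge, and an edge $b_cw_c$ for each corner $c$, that is, for each incidence of a vertex with a face. We use two known facts about it.

- Its height fluctuation, restricted to the faces of the Ising graph, has the law of the nesting field [DL].
- Its inverse Kasteleyn matrix is, up to a phase, one half of the order–disorder correlator of two corners [DLQ, §3]. For corners $c,c'$ of the outer face at distinct vertices $p,q$, this reads $C(b_c,w_{c'})=\frac12\langle\sigma_p\sigma_q\rangle$.

For each marked Ising vertex $p$, choose an outer corner $c$ at $p$ and mark $b_c$ and $w_c$ with the angle $\theta(p)$. The resulting sequence is asymptotically critical. Every face of Dubédat's graph shares a vertex with a face of the Ising graph, so Theorem 1.2 gives the claim. ∎

## 9. Further directions

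**Partial data.** The proof uses marked vertices around the whole circle. It would be interesting to assume Definition 1.1 on a single arc. Such a version would have to allow frozen regions along the rest of the boundary.

**Convergence in law.** Remark 1.3 shows that one-point variances are not controlled by boundary data in general. For reduced graphs, a quantitative form of Theorem 6.1 might give tightness of $H$ as a random distribution.

**Other critical points.** The cyclically symmetric point satisfies Definition 1.1 for every dense boundary condition. We do not know which pairs, consisting of a point of a critical cell and a boundary condition, satisfy it in general. This is now a question about the boundary measurement formula of [Gal1] alone.
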